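# Minimax matching equals Hausdorff distance in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shor and Yukich proved in 1991 that, for $d\ge3$, the minimax matching length of $n$ random points in $[0,1]^d$ has order $(\log n/n)^{1/d}$. We show that with high probability it is exactly equal to its trivial lower bound, the Hausdorff distance. This holds for matching to a grid, to a second sample, or to the underlying measure, and for continuous positive densities on convex polytopes, $C^1$ domains and closed manifolds. It proves a conjecture of Higgs, Penrose and Yang in a strong form, and it yields the sharp constant in the Shor–Yukich theorem together with limit laws.

## 1. Introduction

### 1.1 The problem

Throughout, $d\ge3$ and $\Omega$ is one of the following:

1. a compact connected smooth Riemannian $d$-manifold without boundary;
2. the closure of a bounded connected open subset of $\mathbb R^d$ with $C^1$ boundary;
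3. a compact convex polytope in $\mathbb R^d$ with nonempty interior.

We write $|xy|$ for the distance, which is geodesic in the first case and Euclidean otherwise. Let $\mu$ be a probability measure on $\Omega$ with a continuous, strictly positive density $f$. Let $X_1,X_2,\dots$ be independent with law $\mu$, and put $\mu_n=\frac1n\sum_{i\le n}\delta_{X_i}$.

The distance $W_\infty$ between two probability measures is the least $r$ for which they have a coupling supported on $\{|xy|\le r\}$. We study $W_n=W_\infty(\mu_n,\sigma_n)$ for three targets $\sigma_n$.

* **(S) Semi-discrete.** Here $\sigma_n=\mu$.
* **(G) Grid.** Here $\sigma_n$ is uniform on $n$ deterministic points with mutual distances at least $cn^{-1/d}$, and $W_\infty(\sigma_n,\mu)=o((\log n/n)^{1/d})$. We allow $n$ to run along a subsequence. The classical example is the regular grid in the cube.
* **(B) Bipartite.** Here $\sigma_n=\frac1n\sum_{i\le n}\delta_{Y_i}$, where $(Y_i)$ is an independent copy of $(X_i)$.

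In (G) and (B), $W_n$ is the least possible length of the longest edge in a perfect matching between the two point sets.

Let $H_n$ be the Hausdorff distance between the supports of $\mu_n$ and $\sigma_n$. Clearly $W_n\ge H_n$. In (S), $H_n$ is the covering radius of the sample.

### 1.2 Previous results

Shor and Yukich [18] proved that $W_n$ has order $(\log n/n)^{1/d}$ for the uniform cube. García Trillos and Slepčev [6] extended this to Lipschitz domains and densities bounded above and below. Closed manifolds are treated in [5]. These upper bounds have unspecified constants. To my knowledge, even the existence of $\lim nW_n^d/\log n$ has been open for every $d\ge3$. For transport costs with a finite exponent in the cube, the analogous limit exists; see Goldman and Trevisan [7].

In the unit square the order is $n^{-1/2}(\log n)^{3/4}$, by Leighton and Shor [13]. Cheng, Otto, Palmieri and Wachtel [3] recently proved that a limiting constant exists there. In that case $W_n/H_n\to\infty$ in probability.

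The lower bound $H_n$ is much better understood. Janson [10] and Penrose [16] found the asymptotics of the covering radius. Higgs, Penrose and Yang [8] found limit laws for the one-sided threshold $H_n'=\max_j\min_i|X_iY_j|$ in case (B). In their introduction they write that it is "tempting to conjecture" that the lower bound $H_n$ for $W_n$ is asymptotically sharp in sufficiently high dimensions. They also predict that $\lim\mathbb P(H_n\le r_n)=\lim\mathbb P(H'_n\le r_n)^2$.

### 1.3 New results

We prove both statements. The first holds as an exact identity, in the optimal range of dimensions.

**Theorem 1.** *For every $d\ge3$, $\mathbb P(W_n=H_n)\to1$. More precisely,*
$$\mathbb P(W_n\ne H_n)\le\begin{cases}C\exp\big(-c(\log n)^{1-1/d}\big)&\text{in (S) and (G)},\\ C(\log n)^{1-d/2}&\text{in (B)}.\end{cases}$$

Thus, with high probability, the bipartite random geometric graph acquires a perfect matching at the very radius at which its last isolated vertex disappears.

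To state the constant, let $\theta_d$ be the volume of the unit ball. We define the *faces* $F$ of $\Omega$ and their angular volumes $\omega_F$ as follows.

* $\Omega$ is always a face, with $\omega_\Omega=\theta_d$.
* A $C^1$ domain has one further face, $\partial\Omega$, with $\omega_{\partial\Omega}=\theta_d/2$.
* A polytope has its usual nonempty faces, and $\omega_F$ is the volume of the part of the unit ball lying in the tangent cone at $F$.

Put
$$v_F=\omega_F\min_Ff,\qquad \kappa=\max_F\frac{\dim F}{d\,v_F}.$$

**Theorem 2.** *In all three cases, $nW_n^d/\log n\to\kappa$ almost surely and in $L^p$ for every $p<\infty$. For the uniform distribution on $[0,1]^d$,*
$$\kappa=\frac{2^{d-1}}{d\,\theta_d}.$$

This is the constant that Penrose [16] found for the covering radius. The new content is the upper bound on $W_n$.

Let $B(x,r)$ be the closed ball in $\Omega$. Let $\bar\alpha=n\sigma_n$ in (G), and $\bar\alpha=n\mu$ otherwise. Define
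$$I_n(r)=\int e^{-n\mu(B(x,r))}\,\bar\alpha(dx).$$

**Theorem 3.** *Uniformly in $r\ge0$, we have $\mathbb P(W_n\le r)=e^{-I_n(r)}+o(1)$ in case (G). In case (B), again uniformly in $r$,*
$$\mathbb P(W_n\le r)=e^{-2I_n(r)}+o(1),\qquad \mathbb P(H'_n\le r)=e^{-I_n(r)}+o(1).$$

**Corollary 4.** *Let $\Omega$ have volume $1$, let $f\equiv1$, and fix $x\in\mathbb R$.*

*(a) In case (B) on $[0,1]^d$, with $\gamma=(d-1)(d-2)/d$,*
$$\mathbb P\Big(2^{2-d}\theta_dnW_n^d-\tfrac2d\log n+\gamma\log\log n\le x\Big)\to\exp\Big(-d(d-1)2^{(d-2)^2}\theta_{d-1}^{2-d}\kappa^{-\gamma}e^{-x}\Big).$$

*(b) In case (B) on a closed manifold, $\mathbb P(\theta_dnW_n^d-\log n\le x)\to\exp(-2e^{-x})$.*

*(c) In case (S) on a $C^2$ domain,*
$$\mathbb P\Big(\tfrac12\theta_dnW_n^d-(1-\tfrac1d)\log n-(d-2+\tfrac1d)\log\log n\le x\Big)\to\exp\big(-c_{d,1}|\partial\Omega|e^{-x}\big).$$
*Here $|\partial\Omega|$ is the surface area and $c_{d,1}$ is the explicit constant of [16]. For example, $c_{3,1}=\pi^{5/3}/16$.*

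### 1.4 Method

We follow the scheme by which Balister, Bollobás, Sarkar and Walters [2] obtained a critical constant for connectivity of the $k$-nearest neighbour graph. One shows that the obstructions to a global property are small, reduces them to boundedly many local configurations, and weighs the exponential cost of each configuration against the number of places where it can occur.

Our obstructions are violations of Hall's condition. Section 3 shows that they may be taken small. Section 4 finds the cheapest configuration using the Brunn–Minkowski inequality. Section 5 shows that the last obstruction is simply an empty ball. Each of these steps uses $d>2$.

Several other ideas are borrowed. Comparing discrepancy with perimeter goes back to Leighton and Shor [13], and summing over scales to [1, 18]. The nested partitions are a simple form of Christ's construction [4]. The use of Brunn–Minkowski in convex cones is due to Lions and Pacella [14]. Treating very small clusters separately is familiar from Penrose's work on connectivity [15].

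## 2. Preliminaries

Constants $c,C>0$ do not depend on $n$, and $n$ is always large. Put
$$L=\log n,\qquad \ell=(L/n)^{1/d},\qquad \alpha=n\sigma_n,\qquad\beta=n\mu_n,\qquad\lambda=n\mu .$$
For $A\subseteq\Omega$, let $A^r=\{x\in\Omega:\operatorname{dist}(x,A)\le r\}$.

The Hall–Strassen theorem [19] states that $W_n\le r$ if and only if $\alpha(A)\le\beta(A^r)$ for every compact $A$. Call a compact set $A$ an *$r$-obstruction* if
$$\alpha(A)>\beta(A^r)\quad\text{(first kind)}\qquad\text{or}\qquad\beta(A)>\alpha(A^r)\quad\text{(second kind)}.$$
An $r$-obstruction is also an $r'$-obstruction for every $r'\le r$.

Let $\alpha^*=\alpha$ in (B), and $\alpha^*=\lambda$ otherwise. There is a deterministic $w=o(\ell)$ such that, for all compact $A$,
$$\alpha(A)\le\alpha^*(A^w),\qquad\alpha^*(A)\le\alpha(A^w).\tag{1}$$
The measures $\alpha^*$ and $\beta$ are independent. For $\xi\in\{\alpha^*,\beta\}$ and bounded $g$,
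$$\mathbb E\exp\Big(\int g\,d\xi\Big)\le\exp\Big(\int(e^g-1)\,d\lambda\Big).\tag{2}$$
For a sample this follows from $(1+u)^n\le e^{nu}$. For $\xi=\lambda$ it follows from $g\le e^g-1$.

**Lemma 5.** *There is $\Lambda\ge1$ such that the following hold, uniformly in $x,y\in\Omega$.*

*(a) $cs^d\le\mu(B(x,s))\le Cs^d$ for $0<s\le10\operatorname{diam}\Omega$.*

*(b) The points $x,y$ are joined by a path in $\Omega$ of length at most $\Lambda|xy|$.*

*(c) For small $s$ there is a closed set $U$, with $B(x,s)\subseteq U\subseteq B(x,\Lambda s)$, whose boundary relative to $\Omega$ is connected.*

*(d) For Lipschitz $\varphi$ and $s>0$,*
$$\iint_{|xy|\le s}|\varphi(x)-\varphi(y)|\,d\mu\,d\mu\le Cs^{d+1}\int|\nabla\varphi|\,d\mu.$$

*(e) For small $r$ and $|xy|\le2r$, we have $\mu(B(x,r)\triangle B(y,r))\ge cr^{d-1}|xy|$.*

*Proof.* The space $\Omega$ is connected and is covered by finitely many bi-Lipschitz charts onto relatively open subsets of a closed half-space. This gives (a) and (b). For (c), pull back a ball of the half-space centred at the image of $x$. Its relative boundary is a sphere or a spherical cap.

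For (d) in a Euclidean domain, subtract the mean of $\varphi$. The Poincaré inequality and the Sobolev extension theorem give an extension $\tilde\varphi\in W^{1,1}(\mathbb R^d)$ with $\|\nabla\tilde\varphi\|_1\le C\|\nabla\varphi\|_1$. Now use $\|\tilde\varphi(\cdot+u)-\tilde\varphi\|_1\le|u|\,\|\nabla\tilde\varphi\|_1$. On a manifold, use the same translation estimate in charts for small $s$, and the Poincaré inequality for $s$ bounded below.

For (e), let $s=|xy|>0$ and let $e$ be the unit vector at $y$ pointing to $x$. By the uniform interior cone condition, there is a spherical cap of fixed size consisting of directions $u$ for which the geodesic $z(t)$, $0\le t\le2r$, from $y$ in direction $u$ stays in $\Omega$. The law of cosines gives
$$|xz(r)|^2-r^2=s^2-2rs\langle u,e\rangle+O(r^2s^2).$$
After discarding a thin slab of directions, we keep a set of directions of measure at least $c$ on which $|\langle u,e\rangle-s/(2r)|\ge c$. For these, $\big||xz(r)|-r\big|\ge c's$, where we may take $c'\le1/4$. So $z(t)$ lies in exactly one of the two balls, either for all $t\in(r-c's,r)$ or for all $t\in(r,r+c's)$. Integrate in polar coordinates. ∎

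## 3. Obstructions can be taken small

**Proposition 6.** *Fix $0<a\le1\le b$ and $q>0$. There is $M$ such that the following holds with probability $1-O(n^{-q})$. For every $r\in[a\ell,b\ell]$ with $W_n>r$, there is an $r$-obstruction of diameter at most $M\ell$.*

*Proof.* We use parameters $h,\varepsilon,N,R$, to be chosen in that order, and we set $M=2R$. In this proof the constants $c_0,c,C$ do not depend on these parameters.

**Step 1: nested partitions.** Let $s_k=10^ka\ell/40$, and let $\mathcal N_k$ be a maximal $s_k$-separated subset of $\Omega$. Stop at the first $J$ with $s_J>\operatorname{diam}\Omega$.

The blocks of level $0$, called *cells*, are the Voronoi cells of $\mathcal N_0$. To form the blocks of level $k+1$, assign each block of level $k$ to the point of $\mathcal N_{k+1}$ nearest its centre. Break ties by a fixed order.

Since $s_0+\dots+s_{k-1}\le s_k/9$, a block $Q$ of level $k$ with centre $z$ satisfies
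$$B(z,s_k/4)\subseteq Q\subseteq B(z,2s_k).$$
The only block of level $J$ is $\Omega$. Every cell $Q$ has diameter at most $a\ell/10$ and satisfies $c_0L\le\lambda(Q)\le CL$.

**Step 2: two likely events.** Let $\nu=\alpha^*-\beta$. By Bernstein's inequality and a union bound over the $O(n)$ blocks, with probability $1-O(n^{-q})$ every block $Q$ of every level $k$ satisfies
$$|\nu(Q)|\le C\sqrt{L\lambda(Q)}\le C\,10^{-kd/2}\lambda(Q).\tag{3}$$

Call a cell $Q$ *atypical* if $\alpha^*(Q)$ or $\beta(Q)$ differs from $\lambda(Q)$ by more than $\varepsilon L$, where $\varepsilon<1$. There is $t=t(\varepsilon)$, **independent of $R$**, such that with probability $1-O(n^{-q})$,
$$\text{no ball of radius }3R\ell\text{ meets more than }t\text{ atypical cells.}\tag{4}$$
Indeed, among any $4j$ atypical cells, some $j$ deviate for the same measure in the same direction. By Bernstein's inequality applied to their union, this has probability at most $4e^{-c\varepsilon^2jL}$ for given cells. For fixed $R$, only $O(n)$ sets of $j$ cells meet a common ball of radius $3R\ell$. So it suffices to take $c\varepsilon^2j\ge q+1$ and $t=4j$.

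From now on assume (3) and (4). Suppose, for a contradiction, that $r\in[a\ell,b\ell]$, that $W_n>r$, and that no $r$-obstruction has diameter at most $M\ell$.

For compact $A$, put $Z(A)=\{x:\operatorname{dist}(x,A)=r/2\}$. Among the $r$-obstructions of the first kind, choose $A$ to minimise the number $m$ of cells meeting $Z=Z(A)$. Let $\Gamma$ be the set of these cells. Since $A\neq\emptyset$, $A^r\ne\Omega$ and $\Omega$ is connected, we have $m\ge1$.

**Step 3: $Z$ has no small isolated piece.** Let $x\in Z$ and $\ell\le s\le R\ell/\Lambda$. Take $U$ from Lemma 5(c), with relative boundary $\Sigma$. Note that $\operatorname{diam}U\le M\ell$. We claim that
$$\operatorname{dist}(\Sigma,Z)\le2\Lambda^2r.\tag{5}$$

Suppose not, and put $\Sigma^+=\Sigma^{2\Lambda r}$. By Lemma 5(b), each point of $\Sigma^+$ is joined to the connected set $\Sigma$ by a path avoiding $Z$. Hence $\operatorname{dist}(\cdot,A)-r/2$ has a constant nonzero sign on $\Sigma^+$. Lemma 5(b) also gives
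$$u\in U,\quad v\notin U,\quad |uv|\le2r\quad\Longrightarrow\quad u,v\in\Sigma^+.\tag{6}$$
For either sign we construct an obstruction $A'$ of the first kind with $Z(A')\subseteq Z\setminus U$. Since the cell containing $x$ lies in $U$, this contradicts the minimality of $m$.

*Case 1: $\operatorname{dist}(\cdot,A)>r/2$ on $\Sigma^+$.* The sets $A\cap U$ and $A'=A\setminus U$ are compact. By (6) they are more than $2r$ apart, so their $r$-neighbourhoods are disjoint. The set $A\cap U$ is too small to be an obstruction, so
$$\alpha(A')-\beta((A')^r)\ge\alpha(A)-\beta(A^r)>0.$$
A point of $Z(A')$ is more than $r/2$ from $A\cap U$, so it lies in $Z$. It lies outside $U$ by (6), because $A'$ misses $\Sigma^+$.

*Case 2: $\operatorname{dist}(\cdot,A)<r/2$ on $\Sigma^+$.* Put $A'=A\cup U$. By (6), $(A')^r=A^r\cup U$. Let $P$ be the set of sample points $X_i$ in $U\setminus A^r$. Then $P$ misses $\Sigma^+$, so $P^r\subseteq U\setminus A$ by (6). The set $P$ is too small to be an obstruction, so $\alpha(P^r)\ge\beta(P)$. Therefore
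$$\alpha(A')\ge\alpha(A)+\alpha(P^r)>\beta(A^r)+\beta(P)=\beta((A')^r).$$
A point of $Z(A')$ lies outside $U$ and outside $\Sigma^+$. By (6) it is more than $2r$ from $U$, so it lies in $Z$. This proves (5).

Now apply (5) with $s=u_j:=(8\Lambda)^j\Lambda^2b\ell$ for $j=1,\dots,N$, taking $R$ so large that $R\ell\ge2\Lambda u_N+\ell$. For each $j$ we obtain a point of $Z$ whose distance from $x$ lies in $[u_j/2,2\Lambda u_j]$. These points lie in distinct cells. So for every $x\in Z$, the ball $B(x,R\ell)$ contains at least $N$ cells of $\Gamma$.

A maximal subset of $Z$ with mutual distances greater than $2R\ell$ therefore has at most $m/N$ points. The balls of radius $3R\ell$ about these points cover $Z^{R\ell}$. By (4),
$$\text{at most }tm/N\text{ atypical cells meet }Z^{R\ell}.\tag{7}$$

**Step 4: a set with large discrepancy.** Let $S$ be the union of the cells meeting $A^{r/2}$. Then $S\subseteq A^r$. Also $S$ contains the disjoint sets $A^w$ and $\bigcup\Gamma$. By (1),
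$$\alpha^*(A^w)\ge\alpha(A)>\beta(A^r)\ge\beta(S).$$
If $\varepsilon\le c_0/2$ and $N\ge2t$, then (7) gives
$$\nu(S)>\alpha^*\Big(\bigcup\Gamma\Big)\ge\frac{c_0}4\,mL.\tag{8}$$

**Step 5: the discrepancy is small.** Let $\Pi_k$ denote $\lambda$-averaging over the blocks of level $k$, and let $\|\cdot\|$ be the norm of $L^1(\lambda)$. By Lemma 5(b),
$$x\in A^{r/2},\quad y\notin A^{r/2}\quad\Longrightarrow\quad x,y\in Z^{\Lambda|xy|}.\tag{9}$$

Put $\varphi=\max\{0,\,1-\operatorname{dist}(\cdot,A^{r/2})/\ell\}$. By (9), both $\varphi-1_S$ and $\nabla\varphi$ vanish almost everywhere outside $Z^{\Lambda\ell}$. This set has $\lambda$-measure at most $CmL$. Hence $\|\varphi-1_S\|\le CmL$ and $\|\nabla\varphi\|\le CmL/\ell$. Lemma 5(a) and (d) give $\|\varphi-\Pi_k\varphi\|\le Cs_k\|\nabla\varphi\|$. Since $\Pi_k$ is a contraction,
$$\|1_S-\Pi_k1_S\|\le C\,10^kmL.$$

The function $\Pi_k1_S-\Pi_{k+1}1_S$ is constant on blocks of level $k$. Also $\Pi_J1_S$ is constant and $\nu(\Omega)=0$. So (3) yields
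$$\Big|\int\Pi_h1_S\,d\nu\Big|\le C\sum_{k=h}^{J-1}10^{-kd/2}\,\|\Pi_k1_S-\Pi_{k+1}1_S\|\le CmL\sum_{k\ge h}10^{k(1-d/2)}\le C\,10^{-h/2}mL.$$
The last inequality uses $d\ge3$.

The remainder $g=1_S-\Pi_h1_S$ is constant on cells and satisfies $|g|\le1$. It vanishes outside the blocks of level $h$ that meet both $S$ and its complement. Such a block meets both $A^{r/2}$ and its complement, so it lies in $Z^{4\Lambda s_h}$ by (9).

Thus $g$ is supported on at most $C_hm$ cells, where $C_h$ depends on $h$ but not on $\varepsilon,N,R$. These cells lie in $Z^{R\ell}$ if $R$ is large. A typical cell has $|\nu(Q)|\le2\varepsilon L$, and every cell has $|\nu(Q)|\le CL$ by (3). Using (7), we conclude that
$$\nu(S)\le\Big(C\,10^{-h/2}+2C_h\varepsilon+\frac{C\,t(\varepsilon)}N\Big)mL.$$
Choose $h$ large, then $\varepsilon$ small, then $N$ large, and finally $R$ as required above. This contradicts (8). ∎

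## 4. The cost of a small obstruction

**Lemma 7.** *Fix $0<\delta<M$. There are $\eta,C>0$ such that the following holds for all small $r$. For every compact $D\subseteq\Omega$ with $\delta r\le\operatorname{diam}D\le Mr$, there is a face $F$ with $D\subseteq F^{Cr}$ and*
$$\sqrt{\mu(D^r)}-\sqrt{\mu(D)}\ge(1+\eta)\sqrt{v_Fr^d}.$$

*Proof.* First let $K\subset\mathbb R^d$ be a convex body of volume $\omega$. We claim that there is $\eta_0>0$ such that every compact $E\subset\mathbb R^d$ of diameter at least $\delta/2$ satisfies
$$\sqrt{\operatorname{vol}(E+K)}-\sqrt{\operatorname{vol}E}\ge\sqrt\omega+\eta_0.\tag{10}$$
The set $E+K$ contains two translates of $K$ that differ by a vector of length at least $\delta/2$. By compactness, $\operatorname{vol}(E+K)\ge\omega+c$. This proves (10) when $\operatorname{vol}E$ is below a small constant.

In general, write $\operatorname{vol}E=u^d$. By the Brunn–Minkowski inequality [17], the left side of (10) is at least
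$$(u+\omega^{1/d})^{d/2}-u^{d/2}.$$
This equals $\sqrt\omega$ at $u=0$ and is strictly increasing in $u$, because $d>2$. The claim follows.

Next we find a face $F$ with $D\subseteq F^{Cr}$, a convex body $K$ of volume $\omega_F$ from a fixed finite list, and a $(1+o(1))$-bi-Lipschitz chart $\psi$ around $D^r$ such that
$$\psi(D^r)\supseteq\psi(D)+r'K,\qquad r'=(1-o(1))r.\tag{11}$$
Here $o(1)$ is uniform as $r\to0$.

* On a manifold, take $F=\Omega$, normal coordinates, and $K$ the unit ball.
* In a $C^1$ domain with $\operatorname{dist}(D,\partial\Omega)>r$, take $F=\Omega$, the identity chart, and $K$ the unit ball.
* In a $C^1$ domain with $\operatorname{dist}(D,\partial\Omega)\le r$, take $F=\partial\Omega$. After a rigid motion, $\Omega$ is locally $\{y_d\ge g(y')\}$, with $\nabla g=o(1)$ within distance $O(r)$ of $D$. Take $\psi(y)=(y',y_d-g(y'))$, and let $K$ be the upper half of the unit ball.
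* In a polytope, consider the facets whose hyperplanes are within distance $r$ of $D$. By compactness, for small $r$ they intersect in a nonempty face $F$. (If there are none, $F=\Omega$.) By Hoffman's bound [9], the distance from a point of $\Omega$ to $F$ is at most a constant times its largest distance to these hyperplanes. Hence $D\subseteq F^{Cr}$. Let $K$ be the part of the unit ball in the tangent cone at $F$. Then $D+rK\subseteq\Omega$, so the identity chart works.

On $D^r$, the density $f$ is constant up to a factor $1+o(1)$ and is at least $\min_Ff-o(1)$. All volumes involved are $O(r^d)$. The lemma now follows from (11) and from (10) with $E=\psi(D)/r'$. ∎

Put $\rho_*=\kappa^{1/d}$.

**Proposition 8.**

*(a) Fix $\rho>\rho_*$ and $M$. A $\rho\ell$-obstruction of diameter at most $M\ell$ exists with probability $O(n^{-c(\rho)})$, where $c(\rho)>0$ is independent of $M$ and tends to infinity with $\rho$. Almost surely, such an obstruction exists for only finitely many $n$.*

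*(b) Fix $0<\delta<M$. There is $\rho\in(0,\rho_*)$ such that a $\rho\ell$-obstruction with diameter in $[\delta\ell,M\ell]$ exists with probability $O(n^{-c})$.*

*Proof.* Fix $\varepsilon\in(0,\rho/4)$ and a maximal $\varepsilon\ell$-separated set $\mathcal N\subseteq\Omega$. Put $\rho'=\rho-4\varepsilon$ and $r'=\rho'\ell$. To a $\rho\ell$-obstruction $A$ we associate the *configuration*
$$D=(\mathcal N\cap A^{\varepsilon\ell})^{2\varepsilon\ell}.$$
Then $A^{\varepsilon\ell}\subseteq D\subseteq A^{3\varepsilon\ell}$. Since $w\le\varepsilon\ell$, (1) gives
$$\alpha^*(D)>\beta(D^{r'})\qquad\text{or}\qquad\beta(D)>\alpha^*(D^{r'}).\tag{12}$$
For a fixed $D$, by (2) and independence, each of these events has probability at most
$$\inf_{u\ge0}\exp\big((e^u-1)\lambda(D)+(e^{-u}-1)\lambda(D^{r'})\big)=\exp\Big(-\big(\sqrt{\lambda(D^{r'})}-\sqrt{\lambda(D)}\big)^2\Big).\tag{13}$$

The diameter of $D$ lies between $\max\{\operatorname{diam}A,\varepsilon\ell\}$ and $(M+6\varepsilon)\ell$. So Lemma 7, at radius $r'$, assigns a face $F$ to $D$. There are $O(\ell^{-\dim F})$ points of $\mathcal N$ within distance $O(\ell)$ of $F$, and each belongs to $O(1)$ configurations. Since $\dim F/d\le\kappa v_F$, the total probability is at most
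$$C\sum_Fn^{\dim F/d-(1+\eta)^2v_F\rho'^d}\le C\sum_Fn^{-v_F((1+\eta)^2\rho'^d-\kappa)}.\tag{14}$$

For the probability bound in (a), choose $\varepsilon$ so that $\rho'=(\rho+\rho_*)/2$, and discard $\eta$.

For (b), we have $\operatorname{diam}D\ge\delta\ell$. So a single $\eta$ works for all $\varepsilon\le1$ and all $\rho'\in[\rho_*/2,\rho_*]$. Choose $\rho<\rho_*$ and $\varepsilon$ so that $\rho'$ is in this range and $(1+\eta)^2\rho'^d>\kappa$.

For the almost sure statement in (a), treat all $n\in[n_0,n_1]$ together, where $n_1=\lfloor(1+\varepsilon')n_0\rfloor$. Use the value of $\ell$ and the net belonging to $n_1$, and replace $M$ by $2M$. Both $\alpha^*$ and $\beta$ increase with $n$. So an obstruction for any such $n$ implies (12), with the left sides evaluated at time $n_1$ and the right sides at time $n_0$. The exponent in (13) becomes
$$\Big(\sqrt{n_0\mu(D^{r'})}-\sqrt{n_1\mu(D)}\Big)^2.$$
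Since $\mu(D^{r'})=O(r'^d)$, Lemma 7 shows that for small $\varepsilon'$ the bracket is at least $\sqrt{n_1v_Fr'^d}$. The whole range of $n$ therefore contributes probability $O(n_1^{-c(\rho)})$. Apply the Borel–Cantelli lemma along a geometric sequence of ranges. ∎

**Lemma 9.** *If $0<\rho<\rho_*$, then $\mathbb P(H_n\le\rho\ell)\le C\exp(-n^c)$.*

*Proof.* Fix $\rho'\in(\rho,\rho_*)$. Let $F$ attain the maximum defining $\kappa$, and let $j=\dim F\ge1$. Then $v_F\rho'^d<j/d$.

Take a small fixed piece of the relative interior of $F$ on which $f$ is close to $\min_Ff$. In it we can choose $N\ge c\ell^{-j}$ points $z_i$ such that the balls $B_i=B(z_i,\rho'\ell)$ are disjoint and $\lambda(B_i)\le(j/d-2\varepsilon)L$, for some fixed $\varepsilon>0$. Thus $\mathbb P(\beta(B_i)=0)\ge n^{-j/d+2\varepsilon-o(1)}$.

Call $i$ *marked* if the support of $\sigma_n$ meets $B(z_i,(\rho'-\rho)\ell)$. In (S) and (G), every $i$ is marked. In (B), at least $N/2$ are marked except with probability at most $2^Ne^{-cLN}$.

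Condition on $\sigma_n$, and suppose at least $N/2$ indices are marked. Multinomial counts are negatively associated [11]. So the probability that $\beta(B_i)\ge1$ for all marked $i$ is at most the product of the individual probabilities, which is at most $\exp(-n^\varepsilon)$. If $\beta(B_i)=0$ for some marked $i$, then $H_n>\rho\ell$. ∎

**Proof of Theorem 2.** Proposition 6 with $q=2$ and Proposition 8(a) give $\limsup W_n/\ell\le\rho_*$ almost surely. Lemma 9 gives $\liminf W_n/\ell\ge\rho_*$ almost surely.

The same two propositions show that for each $q$ there is $\rho$ with $\mathbb P(W_n>\rho\ell)=O(n^{-q})$. Since $W_n\le\operatorname{diam}\Omega$, every moment of $W_n/\ell$ is bounded. This gives convergence in $L^p$.

In the uniform cube, a $j$-dimensional face has $v_F=2^{j-d}\theta_d$, and $j2^{-j}$ is largest at $j=1$ and $j=2$. This gives the stated value of $\kappa$. ∎

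## 5. The last obstruction is an empty ball

By Lemma 5(a), we can fix $0<a\le1\le b$ with $b>\rho_*$ such that
$$I_n(a\ell)\ge n^{1/2},\qquad I_n(b\ell)\le n^{-1}.$$
The function $I_n$ is continuous and nonincreasing on $[a\ell,b\ell]$. All estimates below are uniform for $r$ in this interval.

Write $B_x=B(x,r)$, $B_{xy}=B_x\cup B_y$ and $p(x)=e^{-\lambda(B_x)}$. We have $2\lambda(B_{xy})=\lambda(B_x)+\lambda(B_y)+\lambda(B_x\triangle B_y)$. So Lemma 5(e) gives
$$e^{-\lambda(B_{xy})}\le\big(p(x)+p(y)\big)\,e^{-c_1L|xy|/\ell}\qquad(|xy|\le2r).\tag{15}$$
With a smaller constant, this also holds for $|xy|$ up to any fixed multiple of $r$, since beyond $2r$ the balls are disjoint.

For $x$ in the support of $\bar\alpha$, we have $\bar\alpha(B(x,s)\setminus\{x\})\le Cns^d$ for all $s>0$. In (G) this uses the separation hypothesis. Hence, for each fixed $c>0$,
$$\int_{y\ne x}e^{-cL|xy|/\ell}\,\bar\alpha(dy)\le Cn(\ell/L)^d=CL^{1-d}.\tag{16}$$

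**Lemma 10.** $\mathbb P(H_n\le r)\le C/I_n(r)$.

*Proof.* Let $V=\alpha(\{x:\beta(B_x)=0\})$. If $H_n\le r$, then $V=0$. Since $n\mu(B_x)^2\to0$ uniformly, $\mathbb EV=(1+o(1))I_n(r)$.

If $|xy|>2r$, the events $\beta(B_x)=0$ and $\beta(B_y)=0$ are negatively correlated. The diagonal contributes at most $\mathbb EV$ to $\mathbb EV^2$. By (15) and (16),
$$\operatorname{Var}V\le\mathbb EV+\iint_{0<|xy|\le2r}e^{-\lambda(B_{xy})}\,d\bar\alpha\,d\bar\alpha\le CI_n(r).$$
Apply Chebyshev's inequality. ∎

Call an obstruction $A$ *heavy* if it is of the first kind with $\alpha(A)>1$, or of the second kind with $\beta(A)>1$. Put $\zeta=L^{2-d}$ in (B). In (S) and (G), put $\zeta=\exp(-c_2L^{1-1/d})$ for a sufficiently small $c_2>0$.

**Lemma 11.** *There is $\delta>0$ such that a heavy $r$-obstruction of diameter at most $\delta\ell$ exists with probability at most $C\zeta I_n(r)+C/n$.*

*Proof.* We take $\delta\le a/2$ sufficiently small. We may assume that an obstruction of the first kind lies in the support of $\alpha$. For a pair $x,y$, write $t=|xy|/\ell$.

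*Case (B).* By symmetry it suffices to treat the first kind. Then $A$ consists of at least two of the $Y_i$. Let $x,y\in A$ realise its diameter, so that $A\subseteq B(x,t\ell)$. Let $\alpha'$ be the counting measure of the other $n-2$ points $Y_i$. Then
$$\beta(B_{xy})\le\alpha(A)-1\le1+\alpha'(B(x,t\ell)).$$
Fix two indices and condition on their positions $x,y$, with $t\le\delta$. Put $z=t^{3/2}+1/L<1$. By Markov's inequality and (2), the event $\beta(B_{xy})\le1+\alpha'(B(x,t\ell))$ has probability at most
$$z^{-1}\exp\Big(-(1-z)\lambda(B_{xy})+z^{-1}\lambda(B(x,t\ell))\Big)\le CL\exp\big(-\lambda(B_{xy})+CLt^{3/2}\big).$$
Here we used $\lambda(B_{xy})\le CL$, $\lambda(B(x,t\ell))\le CLt^d$ and $d\ge3$.

For small $\delta$, (15) bounds this by $CL(p(x)+p(y))e^{-c_1Lt/2}$. Sum over the two indices and integrate using (16). The result is at most $CL^{2-d}I_n(r)$.

*Cases (S) and (G), first kind.* Let $k=\alpha(A)>1$. Every atom of $\alpha$ has mass at most $k/2$. Choose $c$ so small that, with $s=c(k/n)^{1/d}$, we have $\alpha(B(x,s)\setminus\{x\})\le k/4$ for all $x\in A$. Then the pairs $(x,y)\in A^2$ with $|xy|>s$ have $\alpha\otimes\alpha$-measure at least $k^2/4\ge1/4$. Every such pair satisfies
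$$cL^{-1/d}\le t\le\delta,\qquad\beta(B_{xy})\le CLt^d.\tag{17}$$

For a fixed pair in this range of $t$, apply (2) with $g=(2\log t)1_{B_{xy}}$. The last inequality in (17) has probability at most
$$t^{-2CLt^d}\,e^{-(1-t^2)\lambda(B_{xy})}\le e^{-\lambda(B_{xy})+C'Lt^2}\le\big(p(x)+p(y)\big)e^{-c_1Lt/2},$$
provided $\delta$ is small. Since $Lt\ge cL^{1-1/d}$, (16) shows that the expected measure of the set of pairs satisfying (17) is at most $C\zeta I_n(r)$. Apply Markov's inequality.

*Cases (S) and (G), second kind.* For $x\in A$, (1) gives $\beta(A)>\alpha(B_x)\ge\lambda(B(x,r-w))\ge cL$. The set $A$ lies in one of $O(n)$ fixed balls of radius $2\delta\ell$. By the binomial tail bound, such a ball contains at least $cL$ sample points with probability at most $(C\delta^d)^{cL}$. This is at most $n^{-2}$ for small $\delta$. ∎

**Proof of Theorem 1.** Choose $r_0\in[a\ell,b\ell]$ with $I_n(r_0)=\zeta^{-1/2}$. Take $\delta$ from Lemma 11, then $M>\delta$ from Proposition 6 with $q=1$, and then $\rho<\rho_*$ from Proposition 8(b). With probability $1-O(\zeta^{1/2})$, the conclusion of Proposition 6 holds together with all of the following:

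1. $\max\{r_0,\rho\ell\}<H_n\le W_n\le b\ell$, by Lemmas 9 and 10 and Propositions 6 and 8(a).
2. No $\rho\ell$-obstruction has diameter in $[\delta\ell,M\ell]$, by Proposition 8(b).
3. No heavy $r_0$-obstruction has diameter at most $\delta\ell$, by Lemma 11.

Suppose that, in addition, $W_n>H_n$. Proposition 6 with $r=H_n$ gives an $H_n$-obstruction $A$ of diameter at most $M\ell$. It is also a $\rho\ell$-obstruction, so its diameter is less than $\delta\ell$ by item 2.

If $A$ is of the first kind, it meets the support of $\alpha$. By the definition of $H_n$, we have $\beta(A^{H_n})\ge1$, and so $\alpha(A)>1$. If $A$ is of the second kind, then $\alpha(A^{H_n})\ge1$ for the same reason in (G) and (B), and by Lemma 5(a) in (S). So $\beta(A)>1$.

In either case $A$ is a heavy $r_0$-obstruction, which contradicts item 3. Hence $\mathbb P(W_n\neq H_n)=O(\zeta^{1/2})$. ∎

## 6. Limit laws

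**Proof of Theorem 3.** By Theorem 1 we may replace $W_n$ by $H_n$. By monotonicity in $r$, it suffices to treat $r\in[a\ell,b\ell]$ with $I_n(r)=\tau$, for each fixed $\tau\in(0,\infty)$.

Let $V$ count the target points with no $X_i$ within distance $r$. Let $V'$ count the $X_i$ with no target point within distance $r$. Then $H_n\le r$ if and only if $V=V'=0$. In (G) we have $V'=0$, since $w<r$. In (B), $H_n'\le r$ if and only if $V=0$.

Define
$$J_k=\int e^{-\lambda(B_{x_1}\cup\dots\cup B_{x_k})}\,d\bar\alpha^{\otimes k},$$
where the integral is over tuples of distinct points. Call a tuple *separated* if all its mutual distances exceed $2r$. Since $p\le n^{-c}$, we have $\sup_x\int_{B(x,2r)}p\,d\bar\alpha\to0$. So the separated tuples contribute $\tau^k+o(1)$ to $J_k$.

Split any other tuple into clusters, namely the connected components of the relation $|xy|\le2r$. The integrand factorises over the clusters. For a cluster $x_1,\dots,x_j$ with $j\ge2$, apply (15) to a pair realising its diameter. This bounds its factor by
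$$\sum_{i\le j}p(x_i)\prod_{i'\ne i}e^{-cL|x_ix_{i'}|/\ell}.$$
By (16), the integral of this expression is $O(L^{(1-d)(j-1)})=o(1)$. Hence $J_k\to\tau^k$.

In (G), the $k$th factorial moment of $V$ is $(1+o(1))J_k$. By the method of moments [12], $V$ converges in law to a Poisson variable of mean $\tau$.

In (B), condition on the positions $y_1,\dots,y_j$ of $j$ specified target points and $x_1,\dots,x_k$ of $k$ specified sample points. If some $|x_iy_{i'}|\le r$, these points cannot all be isolated. Otherwise they are all isolated with probability
$$(1+o(1))\,e^{-\lambda(\bigcup_i B_{y_i})}\,e^{-\lambda(\bigcup_i B_{x_i})}.$$
So the joint factorial moment $\mathbb E[(V)_j(V')_k]$ is at most $(1+o(1))J_jJ_k$. Restricting to separated $(j+k)$-tuples shows that it is at least $\tau^{j+k}-o(1)$. Therefore $(V,V')$ converges in law to a pair of independent Poisson variables of mean $\tau$. ∎

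**Proof of Corollary 4.** Penrose [16, Theorem 3.1] proves the limit in (c) with the covering radius $H_n$ in place of $W_n$. So (c) follows from Theorem 1.

On a closed manifold, $\mu(B(y,r))=\theta_dr^d(1+O(r^2))$ uniformly in $y$. Hence $I_n(r)\to e^{-x}$ when $\theta_dnr^d=L+x$, and (b) follows from Theorem 3.

For (a), define $r$ by $2^{2-d}\theta_dnr^d=\frac2dL-\gamma\log L+x$. Then $nr^d\sim\kappa L$. Consider a point of the cube with exactly $k$ coordinates within $r$ of $\{0,1\}$, at distances $y_1,\dots,y_k$, and put $y=\sum_i y_i$. The part of its $r$-ball inside the cube has volume
$$2^{-k}\theta_dr^d+2^{1-k}\theta_{d-1}r^{d-1}y+O(r^{d-2}y^2).$$
This volume is also at least $2^{-k}\theta_dr^d+cr^{d-1}y$. Rescale each $y_i$ by $nr^{d-1}$ and apply dominated convergence. The contribution of all such points to $I_n(r)$ is
$$(1+o(1))\binom dk2^{k^2}\theta_{d-1}^{-k}\,n^{1-k/d}\,(\kappa L)^{-k(1-1/d)}\exp\big(-2^{-k}\theta_dnr^d\big).$$

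For $k=d-2$, this tends to $\binom d22^{(d-2)^2}\theta_{d-1}^{2-d}\kappa^{-\gamma}e^{-x}$. For $k=d-1$, it is $O(L^{\gamma/2-(d-1)^2/d})=o(1)$. For $j=d-k\notin\{1,2\}$, it is $n^{(j-2^{j-1})/d+o(1)}=o(1)$. Theorem 3 now gives (a). ∎
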